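\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}

\title[Convergence of perimeters without mean convexity]{Convergence of the perimeters in the Almgren-Taylor-Wang scheme without mean convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hypothesis of Luckhaus and Sturzenhecker that the time-integrated perimeters converge in the Almgren-Taylor-Wang scheme for mean curvature flow. We prove that, in every dimension, it holds for all but countably many members of any strictly nested family of bounded sets of finite perimeter. In particular it holds for generic initial data, for all times and whatever singularities occur. The proof rests on a monotone quantity for nested discrete flows with different time steps. We also verify the hypothesis for every bounded planar set of finite perimeter with negligible boundary, for every smooth non-fattening set in $\R^3$, and for every weakly mean convex or star-shaped $C^2$ set in $\R^n$.
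\end{abstract}

\maketitle

\section{Introduction}

Let $E_0\subset\R^n$, $n\ge2$, be a bounded set of finite perimeter and let $h>0$. The scheme of Almgren-Taylor-Wang \cite{ATW} and Luckhaus-Sturzenhecker \cite{LS} approximates the mean curvature flow of $E_0$ by choosing
\begin{equation}\label{MM}
E_k\in\arg\min_E\Big\{P(E)+\frac1h\int_{E\Delta E_{k-1}}d_{E_{k-1}}\Big\},\qquad k\ge1.
\end{equation}
Here $P$ is the perimeter and $d_F$ is the distance to $\partial F$. Minimizers need not be unique. For any choice of them we call $E_h(t):=E_{\lfloor t/h\rfloor}$ a \emph{discrete flow} with step $h$.

Discrete flows are compact in $L^1$ as $h\downarrow0$, and Chambolle \cite{Ch} showed that they converge to the level set flow if the latter does not fatten. Convergence in $L^1$, however, does not see two sheets of $\partial E_h(t)$ which collapse onto each other. Such hidden boundaries are excluded by assumption in the following classical result.

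\begin{thm}[{Conditional convergence \cite[Theorem 2.3]{LS}}]\label{thm LS}
Let $n\le7$ and $|\partial E_0|=0$. If $h_j\downarrow0$, $E_{h_j}\to E$ in $L^1$, and
\begin{equation}\label{conv}
\lim_{j\to\infty}\int_0^TP(E_{h_j}(t))\,dt=\int_0^TP(E(t))\,dt,
\end{equation}
then $E$ is a $BV$ (that is, distributional) solution of mean curvature flow on $[0,T)$.
\end{thm}

De Philippis and Laux \cite{DL} proved \eqref{conv} for strictly mean convex $C^2$ sets when $n\le7$. Chambolle and Novaga \cite{CN} extended this to anisotropic and crystalline flows of strictly mean convex sets. Recently De Gennaro and Stuvard \cite{DS} showed that, for $n\le 7$, the varifold limits of the scheme are Brakke flows, and deduced \eqref{conv} for data of entropy less than two. For general data, Evans-Spruck \cite{ES4} and Laux-Ullrich \cite{LU} proved that almost every level set of a well-prepared viscosity solution is a unit density Brakke flow and a $BV$ solution, respectively. These two results describe the limit, and do not control the perimeters in \eqref{MM}. As far as we know, \eqref{conv} has been verified past singularities only under a sign or a smallness condition.

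Our main result is that \eqref{conv} holds with very few exceptions, without any such condition. We obtain it in a form which is stable under perturbations of the datum. Let $\X$ be the space of bounded sets of finite perimeter and positive measure, with the metric
\[
|F\Delta G|+|P(F)-P(G)|+\|sd_F-sd_G\|_\infty,
\]
where $sd$ is the signed distance. We write $F^-(t)\subset F^+(t)$ for the open and the closed level set flow of $F$; see Section \ref{sec:basic} for these conventions. We say that $F$ \emph{does not fatten} if $|F^+(t)\setminus F^-(t)|=0$ for a.e.\ $t$.

\begin{defn}
A set $F\in\X$ is \emph{good} if it does not fatten and if
\[
\int_0^T\big|P(A_j(t))-P(F^-(t))\big|\,dt\to0\qquad\text{for all }T<\infty
\]
whenever $A_j$ are discrete flows with steps $h_j\to0$ and $A_j(0)\to F$ in $\X$.
\end{defn}

If $E_0$ is good, then \eqref{conv} holds with $E(t)=E_0^-(t)$ for every $T$, every sequence $h_j\to0$ and every choice of minimizers. We call $\mathcal C\subset\X$ a \emph{chain} if any two distinct members $F,G$ satisfy $F\Subset G$ or $G\Subset F$.

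\begin{thm}\label{thm main}
Let $n\ge2$. In every chain $\mathcal C\subset\X$, all but countably many sets are good.
\end{thm}

No regularity of the sets or of the chain is required. The exceptional members do not depend on the time steps, and no subsequence is extracted.

\begin{cor}\label{cor generic}
Let $n\ge 2$.
\begin{enumerate}[(i)]
\item If $g\in C_c(\R^n)$, then $\{g>s\}$ is good for all but countably many of the levels $s>0$ for which it belongs to $\X$.
\item For $2\le k\le\infty$, the good sets form a dense $G_\delta$ among the bounded open sets of class $C^k$, with the $C^k$ topology.
\end{enumerate}
\end{cor}

In three situations we can show that there is no exception to \eqref{conv} at all.

\begin{thm}\label{thm all}
Let $E_0\in\X$ satisfy one of the following conditions.
\begin{enumerate}[(i)]
\item $n\ge2$, $E_0$ is of class $C^2$, and there are $\alpha,\beta\in\R$, $b\in\R^n$ and a skew-symmetric matrix $S$ such that, with $X(x)=\beta x+Sx+b$, the function $\alpha H+X\cdot\nu$ is non-negative on $\partial E_0$ and does not vanish identically on any component of $\partial E_0$.
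\item $n=2$ and $|\partial E_0|=0$.
\item $n=3$, and $E_0$ is smooth and does not fatten.
\end{enumerate}
Then \eqref{conv} holds for all $T$ whenever $h_j\downarrow0$ and $E_{h_j}\to E$ in $L^1$. In case (i), $E_0$ is good.
\end{thm}

Here $\nu$ is the outer normal and $H=\diver\nu$. Condition (i) is a weak form of the non-fattening condition of Barles-Soner-Souganidis \cite{BSS}. It covers all $C^2$ sets with $H\ge0$ and all star-shaped ones, so it contains the theorem of \cite{DL}. Part (ii) settles the question in the plane, including rough and fattening data. Part (iii) is a short deduction from \cite{DS} and the regularity theory of Bamler-Kleiner \cite{BK}. By \cite[Corollary 1.3]{BK} it applies whenever $\partial E_0$ is an embedded sphere. We do not decide whether \eqref{conv} holds for \emph{every} datum when $n\ge3$.

Together with Theorem \ref{thm LS} we obtain the following unconditional statement.

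\begin{cor}
Let $n\le7$ and $|\partial E_0|=0$. If $E_0$ is good, or is as in Theorem \ref{thm all}, then every $L^1$-limit of the scheme is a $BV$ solution of mean curvature flow.
\end{cor}

The argument of \cite{DL} uses that the scheme preserves outward minimality, and tests this property with a competitor built from the limit. We keep the second idea and replace the first by two observations.
\begin{itemize}
\item Given finitely many nested sets, measure how far each of them is from being outward minimizing inside the next larger one. The scheme does not increase the \emph{sum} of these deficits.
\item This remains true if every set is evolved with its own time step. Thus failures of \eqref{conv} along unrelated sequences of time steps can be added up.
\end{itemize}
The first observation is a counterpart for sets of the $L^1$-bound on $\diver(Du/|Du|)$ of Evans-Spruck \cite{ES4}. The planar case needs a different tool, a two-point monotonicity formula for Brakke flows of curves which do not cross.

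Section \ref{sec:basic} collects the facts we need about the scheme. Section \ref{sec:deficit} contains the monotonicity of the deficit. In Section \ref{sec:main} we prove Theorem \ref{thm main}, Corollary \ref{cor generic} and Theorem \ref{thm all}(i). The rest of Theorem \ref{thm all} is proved in Section \ref{sec:low}, which is the only place where \cite{DS} and \cite{BK} are used.

\section{Basic properties of the scheme and the level set flow}\label{sec:basic}

Inclusions between measurable sets are understood up to null sets. We denote by $\overline F$ and $\overline{F^c}$ the essential supports of $\chi_F$ and $1-\chi_F$, and set
\[
\partial F=\overline F\cap\overline{F^c},\qquad sd_F=\dist(\cdot,\overline F)-\dist(\cdot,\overline{F^c}),\qquad d_F=|sd_F|.
\]
We write $F\subset_\rho G$ if $\dist(\overline F,\overline{G^c})\ge\rho$, or equivalently if $F+y\subset G$ for all $|y|<\rho$. We write $F\Subset G$ if this holds for some $\rho>0$.

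A minimizer of \eqref{MM} with $E_{k-1}=F$ is called a \emph{successor} of $F$, and the empty set is its own successor. Equivalently, a successor minimizes $P(E)+\frac1h\int_Esd_F$. Recall that along a discrete flow the perimeter does not increase, and that a discrete flow which starts in a ball stays in that ball.

\begin{lem}\label{lem basic}
Let $F',G'$ be successors of bounded sets $F,G$ with the same step.
\begin{enumerate}[(i)]
\item We have
\begin{equation}\label{between}
P(F')\le P(C)\qquad\text{whenever }F\cap F'\subset C\subset F\cup F'.
\end{equation}
\item If $F\subset_\rho G$, then $F'\subset_\rho G'$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) follows from minimality, since $C\Delta F\subset F'\Delta F$.

(ii) is the usual comparison principle \cite{Ch}. Test the minimality of $F'$ with $F'\cap G'$ and that of $G'$ with $F'\cup G'$. Submodularity of the perimeter gives $\int_{F'\setminus G'}(sd_F-sd_G)\le0$. Since $sd_F>sd_G$ everywhere, $F'\subset G'$. The same applies to $F+y$ for $|y|<\rho$.
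\end{proof}

For a bounded set $F$ of positive measure let $u^F$ be the viscosity solution \cite{CGG,ES1} of
\[
\partial_tu=|Du|\diver\frac{Du}{|Du|},\qquad u(0)=\max\{-sd_F,-1\},
\]
and put $F^-(t)=\{u^F(t)>0\}$ and $F^+(t)=\{u^F(t)\ge0\}$. We use the convergence of the scheme in the following form, which goes back to \cite{Ch}.

\begin{thm}[{\cite[Theorem 1.4]{CDM}}]\label{thm visc}
Let $u_0$ be continuous and constant outside a compact set. Let $u_h(t)$ be the function obtained by running the scheme, with maximal minimizers, from each superlevel set of $u_0$. Then $u_h$ converges, locally uniformly in $\R^n\times[0,\infty)$, to the viscosity solution with datum $u_0$.
\end{thm}

\begin{cor}\label{cor trap}
Let $F$ be bounded and of positive measure, and let $T<\infty$.
\begin{enumerate}[(i)]
\item For every $\rho>0$ there is $h_0>0$ such that, for every discrete flow $A$ with step less than $h_0$ and all $t\le T$,
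\[
A(0)\subset_\rho F\ \Longrightarrow\ A(t)\subset F^-(t),\qquad F\subset_\rho A(0)\ \Longrightarrow\ F^+(t)\subset A(t).
\]
\item Let $A_j$ be discrete flows with steps $h_j\to0$ and $sd_{A_j(0)}\to sd_F$ uniformly. Then for every $\eps>0$ and all large $j$,
\[
\{u^F(t)\ge\eps\}\subset A_j(t)\subset\{u^F(t)>-\eps\}\qquad\text{for all }t\le T.
\]
In particular, if $F$ does not fatten, then $A_j(t)\to F^-(t)$ in $L^1$ for a.e.\ $t$.
\item At most countably many members of a chain fatten.
\end{enumerate}
\end{cor}

\begin{proof}
Write $u=u^F$ and fix $-1<s<s'$. Compare $A$, by Lemma \ref{lem basic}(ii), with the discrete flow of a superlevel set of $u(0)$ at a level strictly between $s$ and $s'$. By Theorem \ref{thm visc}, for small steps and $t\le T$,
\begin{align*}
A(0)\subset\{u(0)\ge s'\}\ &\Longrightarrow\ A(t)\subset\{u(t)>s\},\\
\{u(0)>s\}\subset A(0)\ &\Longrightarrow\ \{u(t)\ge s'\}\subset A(t).
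\end{align*}
We may assume $\rho,\eps<1$. The choices $(s,s')=(0,\rho)$ and $(-\rho,0)$ give (i). The choices $(-\eps,-\eps/2)$ and $(\eps/2,\eps)$ give (ii).

If $G\Subset F$, then (i), applied to a discrete flow starting strictly between $G$ and $F$, shows that $G^+(t)\subset F^-(t)$. Hence the space-time sets $\{u^F=0\}$ of the members of a chain are pairwise disjoint up to null sets. Only countably many of them can have positive measure.
\end{proof}

\section{The outward deficit of nested sets}\label{sec:deficit}

\begin{defn}
Let $A_0\supset A_1\supset\dots\supset A_N$ be bounded sets of finite perimeter and let $a=\sum_{i=0}^N\chi_{A_i}$. Their \emph{outward deficit} is
\[
\Phi(A_0,\dots,A_N):=\sup\Big\{\int|Da|-\int|Dv|\ :\ v\in BV(\R^n),\ a\le v\le a+1\Big\}.
\]
\end{defn}

Since $\{a>r\}=A_i$ for $r\in(i,i+1)$, the coarea formula gives $\int|Da|=\sum_iP(A_i)$. With $A_{-1}=\R^n$, every competitor $v$ satisfies
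\begin{equation}\label{levels}
A_i\subset\{v>r\}\subset A_{i-1}\qquad\text{for }r\in(i,i+1),\quad 0\le i\le N.
\end{equation}
A single set has zero deficit exactly when it is outward minimizing in $\R^n$. The next lemma therefore extends the preservation of this property by the scheme. Note that it does not involve the time step.

\begin{lem}\label{lem mono}
Let $A_0\supset\dots\supset A_N$ and $A'_0\supset\dots\supset A'_N$ be bounded sets of finite perimeter, and assume that each pair $(F,F')=(A_i,A_i')$ satisfies \eqref{between}. Then
\[
\Phi(A'_0,\dots,A'_N)\le\Phi(A_0,\dots,A_N).
\]
\end{lem}

\begin{proof}
Let $a=\sum\chi_{A_i}$ and $a'=\sum\chi_{A'_i}$, and let $v'\in BV(\R^n)$ satisfy $a'\le v'\le a'+1$. With $\pi(r)=\min\{\max\{r,0\},1\}$ define
\[
v=a+\pi(v'-a),\qquad c=v'-\pi(v'-a).
\]
Then $a\le v\le a+1$. Moreover
\begin{equation}\label{swap}
\int|Dv|+\int|Dc|\le\int|Da|+\int|Dv'|,
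\end{equation}
an inequality familiar from the theory of completely accretive operators \cite{BC}. Indeed, suppose first that $a$ and $v'$ are replaced by $W^{1,1}$ functions. Then $(Dv,Dc)$ equals $(Dv',Da)$ a.e.\ on $\{0<v'-a<1\}$ and $(Da,Dv')$ a.e.\ elsewhere, so equality holds. Mollification and lower semicontinuity give \eqref{swap}.

Next, $c$ lies pointwise between $a$ and $a'$:
\begin{itemize}
\item where $v'<a$, we have $c=v'\in[a',a]$;
\item where $a\le v'\le a+1$, we have $c=a$;
\item where $v'>a+1$, we have $c=v'-1\in[a,a']$.
\end{itemize}
Hence $A_i\cap A_i'\subset\{c>r\}\subset A_i\cup A_i'$ for $r\in(i,i+1)$. By \eqref{between} and the coarea formula, $\int|Da'|\le\int|Dc|$. Together with \eqref{swap} this yields
\[
\int|Da'|-\int|Dv'|\le\int|Da|-\int|Dv|\le\Phi(A_0,\dots,A_N).\qedhere
\]
\end{proof}

If many nested sets are close to a fixed set in volume and in perimeter, their deficit per set is small. The lemma carries this information to all later times.

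\begin{prop}\label{prop key}
Let $E_0\in\X$ and $\eps>0$. There are $N\in\N$ and $\eta\in(0,\eps)$ with the following property. Given $F_1,\dots,F_N\in\X$, $\rho>0$ and $T<\infty$, there is $h_0>0$ such that
\begin{equation}\label{key}
\frac1N\sum_{i=1}^N\Big(P(A_i(t))-P(F_i^-(t))\Big)\le\eps\qquad\text{for all }t\le T
\end{equation}
whenever $A_0,\dots,A_N$ are discrete flows, with possibly different steps less than $h_0$, which satisfy
\begin{align}
&A_i(0)\subset_\rho F_i\subset_\rho A_{i-1}(0)&&\text{for }1\le i\le N,\label{hyp1}\\
&|A_i(0)\Delta E_0|<\eta,\qquad P(A_i(0))<P(E_0)+\eta&&\text{for }0\le i\le N.\label{hyp2}
\end{align}
\end{prop}

\begin{proof}
By lower semicontinuity there is $\eta\in(0,\eps/3)$ such that $P(G)\ge P(E_0)-\eps/3$ whenever $|G\Delta E_0|<2\eta$. Fix $N\ge3(P(E_0)+\eta)/\eps$. By Corollary \ref{cor trap}(i) and \eqref{hyp1} we can choose $h_0$ so that
\begin{equation}\label{interlace}
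A_i(t)\subset F_i^-(t)\subset A_{i-1}(t)\qquad\text{for }t\le T,\quad 1\le i\le N.
\end{equation}
In particular the discrete flows are nested at every time $t\le T$, although their steps differ. Put $\Phi(t)=\Phi(A_0(t),\dots,A_N(t))$.

The family changes at finitely many times in $[0,T]$. At such a time each set either stays the same or is replaced by a successor, and in both cases \eqref{between} holds. Lemma \ref{lem mono} gives $\Phi(t)\le\Phi(0)$.

Let $v$ be a competitor for $\Phi(0)$. By \eqref{levels} and \eqref{hyp2} we have $|\{v>r\}\Delta E_0|<2\eta$ for a.e.\ $r\in(1,N+1)$. Thus $\int|Dv|\ge N(P(E_0)-\eps/3)$, and
\[
\Phi(0)\le(N+1)(P(E_0)+\eta)-N(P(E_0)-\eps/3)\le N\eps.
\]

Now fix $t\le T$. We may assume that all $F_i^-(t)$ have finite perimeter. By \eqref{interlace} the sets $F_i^-(t)\setminus A_i(t)$ are pairwise disjoint, so
\[
v=\chi_{A_0(t)}+\sum_{i=1}^N\chi_{F_i^-(t)}
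\]
is a competitor for $\Phi(t)$. Therefore $\sum_{i=1}^N\big(P(A_i(t))-P(F_i^-(t))\big)\le\Phi(t)\le N\eps$.
\end{proof}

\section{Convergence of the perimeters and proof of Theorem \ref{thm main}}\label{sec:main}

For $T\in\N$ and $F\in\X$ define
\[
L_T(F)=\int_0^TP(F^-(t))\,dt,\qquad\Lambda_T(F)=\sup\,\limsup_{j\to\infty}\int_0^TP(A_j(t))\,dt.
\]
The supremum runs over all sequences of discrete flows with steps $h_j\to0$ and $A_j(0)\to F$ in $\X$.

Suppose that $F$ does not fatten. For each such sequence, Corollary \ref{cor trap}(ii) gives $P(F^-(t))\le\liminf_jP(A_j(t))\le P(F)$ for a.e.\ $t$. Hence $L_T(F)\le\Lambda_T(F)\le TP(F)$, and the negative part of $P(A_j(t))-P(F^-(t))$ tends to zero in $L^1(0,T)$ by dominated convergence. Consequently
\begin{equation}\label{criterion}
F\text{ is good}\iff F\text{ does not fatten and }\Lambda_T(F)\le L_T(F)\text{ for all }T\in\N.
\end{equation}

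\begin{proof}[Proof of Theorem \ref{thm main}]
Suppose that uncountably many members of $\mathcal C$ are not good. By Corollary \ref{cor trap}(iii) and \eqref{criterion}, there are $T\in\N$, $\delta>0$ and an uncountable family $\mathcal C'\subset\mathcal C$ of non-fattening sets with
\[
\Lambda_T(F)>L_T(F)+\delta\qquad\text{for all }F\in\mathcal C'.
\]
The space $L^1(\R^n)\times\R^2$ is separable. Hence there is $E_0\in\mathcal C'$ such that, for every $\eta>0$, infinitely many $F\in\mathcal C'$ satisfy
\begin{equation}\label{close}
|F\Delta E_0|+|P(F)-P(E_0)|+|L_T(F)-L_T(E_0)|<\eta.
\end{equation}
Let $\eps=\delta/(T+2)$, and take $N$ and $\eta$ from Proposition \ref{prop key}. Choose $2N+1$ distinct sets in $\mathcal C'$ which satisfy \eqref{close}. Since $\mathcal C$ is a chain, we can label them so that, for some $\rho>0$,
\[
K_N\subset_{2\rho}F_N\subset_{2\rho}K_{N-1}\subset_{2\rho}\dots\subset_{2\rho}K_1\subset_{2\rho}F_1\subset_{2\rho}K_0.
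\]
Let $h_0$ be given by the proposition. By the definition of $\Lambda_T(K_i)$, there is a discrete flow $A_i$ with step less than $h_0$ such that
\[
\int_0^TP(A_i(t))\,dt>L_T(K_i)+\delta,
\]
and with $A_i(0)$ so close to $K_i$ in $\X$ that \eqref{hyp1} and \eqref{hyp2} hold. Integrating \eqref{key} and using \eqref{close}, we find
\[
\eps T>\frac1N\sum_{i=1}^N\big(L_T(K_i)+\delta-L_T(F_i)\big)\ge\delta-2\eta>\delta-2\eps=\eps T,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor generic}]
The sets in (i) form a chain, with distinct levels giving distinct sets. If a $C^k$ set is moved for a short time along a smooth vector field pointing strictly outward on its boundary, one also obtains a chain. This proves (i) and the density in (ii).

Since $C^k$ convergence implies convergence in $\X$, it remains to show that the good sets form a $G_\delta$ in $\X$. If $F_j\to F$ in $\X$, then $u^{F_j}\to u^F$ uniformly, by the comparison principle. Thus $F\mapsto\int_0^T|\{u^F(t)=0\}|\,dt$ is upper semicontinuous, and the non-fattening sets form a $G_\delta$, which we call $\mathcal N$. If $F\in\mathcal N$, then also $F_j^-(t)\to F^-(t)$ in $L^1$ for a.e.\ $t$, so $L_T$ is lower semicontinuous on $\mathcal N$. By a diagonal argument $\Lambda_T$ is upper semicontinuous. Hence the sets $\{\Lambda_T-L_T<1/m\}$, $T,m\in\N$, are relatively open in $\mathcal N$, and we conclude by \eqref{criterion}.
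\end{proof}

Under condition (i) of Theorem \ref{thm all}, a chain can be built from the flow of $E_0$ itself by means of the symmetries of the scheme.

\begin{proof}[Proof of Theorem \ref{thm all}(i)]
For a short time, $E(t):=E_0^-(t)$ is the classical flow, which is continuous in $C^2$ up to $t=0$, and $E_0^+(t)$ is its closure. The function $f=(\alpha+2\beta t)H+X\cdot\nu$ solves the linearized equation $\partial_tf=\Delta f+|\mathrm{II}|^2f$ on $\partial E(t)$, where $\mathrm{II}$ is the second fundamental form. By the strong maximum principle, $f>0$ at every small time $\tau>0$.

Let $\Psi_s$ be the flow of $-X$. It is a similarity of ratio $\lambda_s=e^{-\beta s}$. For small $\tau>0$ and $s$ near $0$ set
\[
t_s=\tau+(\alpha+2\beta\tau)s,\qquad K_s=\Psi_s(E(t_s)).
\]
At $s=0$ the outer normal velocity of $s\mapsto\partial K_s$ is $-f(\cdot,\tau)<0$. So $K_{s'}\Subset K_s$ for $s<s'$ near $0$. By the invariance and the semigroup property of the level set flow,
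\begin{equation}\label{scaling}
K_s^\pm(t)=\Psi_s\big(E_0^\pm(t_s+\lambda_s^{-2}t)\big).
\end{equation}
Some $K_s$ does not fatten by Corollary \ref{cor trap}(iii), and hence $E_0$ does not fatten.

Fix $T\in\N$ and discrete flows $A^j$ with steps $h_j\to0$ and $A^j(0)\to E_0$ in $\X$. Given $\eps\in(0,1/2)$, take $N$ and $\eta$ from Proposition \ref{prop key}. Choose $\tau$, and then $s_0<s_1<\dots<s_{2N}$, so close to $0$ that the sets $K_{s_i}$ are strictly nested and each $s=s_i$ satisfies
\[
0<t_s<\eps,\qquad|\lambda_s-1|<\eps,\qquad|K_s\Delta E_0|<\eta,\qquad\lambda_s^{n-1}P(E_0)<P(E_0)+\eta.
\]
Let $F_i=K_{s_{2i-1}}$ and, with $s=s_{2i}$,
\[
A_i(t)=\Psi_s\Big(A^j\big(h_j\lfloor t_s/h_j\rfloor+\lambda_s^{-2}t\big)\Big).
\]
This is a discrete flow with step $\lambda_s^2h_j$ which starts from $\Psi_s(A^j(t_s))$. By Corollary \ref{cor trap}(ii), as $j\to\infty$ the set $A^j(t_s)$ is trapped between arbitrarily close inner and outer parallel sets of $E(t_s)$. Moreover $P(A^j(t_s))\le P(A^j(0))\to P(E_0)$. So \eqref{hyp1} and \eqref{hyp2} hold for large $j$, with $\rho$ independent of $j$, and \eqref{key} applies.

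For large $j$, both $P(A^j(t))$ and $P(E(t))$ are at most $P(E_0)+1$ for a.e.\ $t$. A change of variables and \eqref{scaling} therefore give
\[
\Big|\int_0^TP(A_i(t))\,dt-\int_0^TP(A^j(t))\,dt\Big|+|L_T(F_i)-L_T(E_0)|\le C\eps,
\]
with $C=C(n,T,P(E_0))$. Integrating \eqref{key} we obtain
\[
\limsup_{j\to\infty}\int_0^TP(A^j(t))\,dt\le L_T(E_0)+(C+T)\eps.
\]
Since $\eps$ is arbitrary, $E_0$ is good by \eqref{criterion}.
\end{proof}

\section{Hidden boundaries in low dimensions and proof of Theorem \ref{thm all}}\label{sec:low}

In this section $n\le3$, $|\partial E_0|=0$, and $E_{h_j}\to E$ in $L^1$. We recall some standard facts from \cite{LS}, see also \cite[Section 2.1]{DS}. The limit satisfies $E(t)\to E_0$ in $L^1$ as $t\downarrow0$, the boundary $\partial E_h(t)$ is of class $C^2$ for $t\ge h$, and
\begin{equation}\label{L2}
\int_h^\infty\int_{\partial E_h(t)}H^2\,d\HH^{n-1}\,dt\le CP(E_0).
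\end{equation}

\begin{thm}[De Gennaro-Stuvard \cite{DS}]\label{thm DS}
Along a subsequence, $|D\chi_{E_{h_j}(t)}|\rightharpoonup\mu_t$ for every $t\ge0$. For a.e.\ $t$, $\mu_t$ is the mass measure of an integral varifold with generalized mean curvature $\bH$, whose multiplicity is odd a.e.\ on $\partial^*E(t)$ and even a.e.\ elsewhere. Moreover $\bH\in L^2(d\mu_t\,dt)$, and for $0\le t_1<t_2$ and $0\le\phi\in C^1_c(\R^n\times[0,\infty))$,
\begin{equation}\label{Brakke}
\int\phi\,d\mu_{t_2}-\int\phi\,d\mu_{t_1}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+D\phi\cdot\bH-\phi|\bH|^2\big)\,d\mu_t\,dt.
\end{equation}
\end{thm}

All these measures are supported in a fixed ball. Hence $\phi$ need not have compact support, and $P(E_{h_j}(t))\to\mu_t(\R^n)\ge P(E(t))$ for a.e.\ $t$. The theorem can be applied to any subsequence. By dominated convergence, \eqref{conv} therefore follows once we show that
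\begin{equation}\label{goal}
\mu_t(\R^n)\le P(E(t))\qquad\text{for a.e.\ }t.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm all}(ii)]
We show that, at almost every time, the limit consists of curves which do not touch unless they coincide. From such a time on, multiplicities cannot increase.

\medskip\noindent\emph{Step 1: The limit curves do not cross.}
By \eqref{L2} and Fatou's lemma, $W(t):=\liminf_j\int_{\partial E_{h_j}(t)}H^2\,d\HH^1$ is integrable. Call $t>0$ \emph{admissible} if $W(t)<\infty$ and the almost-everywhere statements of Theorem \ref{thm DS} hold at $t$.

Fix an admissible $t$. A closed curve of length $\ell$ has $\int H^2\ge4\pi^2/\ell$. So, along a subsequence realizing $W(t)$, the disjoint Jordan curves forming $\partial E_{h_j}(t)$ are bounded in number and have lengths bounded below. A further subsequence converges in $C^1$ and weakly in $W^{2,2}$. The limit is a unit speed map $\gamma$, defined on a finite union of circles, with
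\[
\mu_t=\gamma_\#(ds),\qquad\bH\mu_t=\gamma_\#(\gamma''ds),\qquad\int|\gamma''|^2\,ds\le W(t).
\]
If two arcs of $\gamma$ are graphs of $C^1$ functions $f,g$ over the same interval, then $f-g$ does not change sign. Otherwise the approximating arcs would meet without coinciding. In particular, two arcs through the same point are tangent there.

We need two estimates. Testing the first variation with the field $(x-x_0)/\max\{|x-x_0|,r\}$ gives
\begin{equation}\label{density}
\mu_t(B_r(x_0))\le r\|\gamma''\|_{L^1}\qquad\text{for all }x_0\in\R^2,\ r>0.
\end{equation}
For the second, let $M(s)=\sup_{\ell\ne0}|\gamma'(s+\ell)-\gamma'(s)|/|\ell|$. By the maximal theorem, $\|M\|_{L^2}\le C\|\gamma''\|_{L^2}$. For two parameters $s,\sigma$ we write $x=\gamma(s)$, $y=\gamma(\sigma)$, $\tau=\gamma'(s)$ and $\tilde\tau=\gamma'(\sigma)$. We claim the following version of Glaeser's inequality:
\begin{equation}\label{Glaeser}
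|\tau\wedge\tilde\tau|^2\le C\big(M(s)+M(\sigma)\big)|x-y|.
\end{equation}
We may assume that $M(s)+M(\sigma)<\infty$ and that the two tangent lines form an angle $\omega\in(0,\pi/2]$. Take its bisector as the horizontal direction and let $\ell=\omega/(10(M(s)+M(\sigma)))$. The arcs of length $2\ell$ centered at $s$ and $\sigma$ are graphs. One has inclination in $[\omega/4,3\omega/4]$ and the other in $[-3\omega/4,-\omega/4]$. Each extends horizontally by at least $\ell/3$ on both sides of its center. Since they do not cross, $|x-y|\ge c\,\omega\ell$ for an absolute constant $c>0$. This proves \eqref{Glaeser}.

\medskip\noindent\emph{Step 2: A two-point inequality.}
Let $G_a$ be the heat kernel of $\R^2$ at time $a$, and for admissible $t$ put
\[
J_a(t)=\iint G_a(x-y)\,|\tau\wedge\tilde\tau|^2\,ds\,d\sigma.
\]
We claim that for every admissible $t_1$ there is $C(t_1)<\infty$ with
\begin{equation}\label{two point}
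\int_{t_1}^\infty J_b(t)\,dt\le C(t_1)\sqrt b\qquad\text{for all }b>0.
\end{equation}
For $0<a<b$ let $k=\int_a^bG_q\,dq$, so that $\Delta k=G_b-G_a$, and consider
\[
I(t)=\iint k(x-y)\,d\mu_t(x)\,d\mu_t(y)=\int_a^b\!\!\int_{\R^2}(G_{q/2}*\mu_t)^2\,dz\,dq.
\]
For fixed $q$ and $z$, inequality \eqref{Brakke} says that $p(t)=(G_{q/2}*\mu_t)(z)\ge0$ satisfies $p(t'')-p(t')\le\int_{t'}^{t''}\zeta$ for all $t'<t''$, with an explicit integrable function $\zeta$. Thus $p$ has bounded variation. Multiplying by $p(t'')+p(t')$ and summing over finer and finer partitions gives $p(t_2)^2-p(t_1)^2\le2\int_{t_1}^{t_2}p\,\zeta$. Integrating in $z$ and $q$ we get $I(t_2)-I(t_1)\le\int_{t_1}^{t_2}R\,dt$, where
\[
R=2\iint\big(Dk(x-y)\cdot\bH(x)-k(x-y)|\bH(x)|^2\big)\,d\mu_t(x)\,d\mu_t(y).
\]
As $k$ is even and non-negative, replacing $|\bH(x)|^2$ by $\bH(x)\cdot\bH(y)$ does not decrease this expression. Integrating by parts along the closed curves and using the symmetry in $(s,\sigma)$, we obtain
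\begin{align*}
R&\le2\iint\big(Dk\cdot\gamma''(s)-k\,\gamma''(s)\cdot\gamma''(\sigma)\big)\,ds\,d\sigma\\
&=-\iint\big(D^2k[\tau,\tau]+D^2k[\tilde\tau,\tilde\tau]-2(\tau\cdot\tilde\tau)D^2k[\tau,\tilde\tau]\big)\,ds\,d\sigma.
\end{align*}
For unit vectors in the plane,
\[
\tau\otimes\tau+\tilde\tau\otimes\tilde\tau-(\tau\cdot\tilde\tau)(\tau\otimes\tilde\tau+\tilde\tau\otimes\tau)=|\tau\wedge\tilde\tau|^2\,\mathrm{Id}.
\]
Hence $R\le J_a-J_b$. By \eqref{density} we have $G_q*\mu_{t_1}\le C(t_1)q^{-1/2}$, so $I(t_1)\le C(t_1)\sqrt b$. Since $I(t_2)\ge0$,
\[
\int_{t_1}^{t_2}J_b\,dt\le C(t_1)\sqrt b+\int_{t_1}^{t_2}J_a\,dt.
\]

It remains to show that the last term vanishes as $a\downarrow0$. By symmetry,
\[
J_a(t)\le2\int j_a(s)\,ds,\qquad j_a(s):=\int_{\{M(\sigma)\le M(s)\}}G_a(x-y)\,|\tau\wedge\tilde\tau|^2\,d\sigma.
\]
By \eqref{density}, $\int G_a(x-y)|x-y|\,d\sigma\le C\|\gamma''\|_{L^1}$. So \eqref{Glaeser} gives
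\[
j_a(s)\le CM(s)\|\gamma''\|_{L^1},\qquad J_a(t)\le CP(E_0)W(t).
\]
For fixed $s$ there are finitely many $\sigma_0$ with $\gamma(\sigma_0)=x$, and at each of them $\gamma'(\sigma_0)=\pm\tau$. As $\sigma\to\sigma_0$,
\[
|\tau\wedge\tilde\tau|^2\le|\sigma-\sigma_0|\,\Big|\int_{\sigma_0}^\sigma|\gamma''|^2\Big|=o(|x-y|).
\]
Away from these parameters $|x-y|$ is bounded below. Hence $j_a(s)\to0$ as $a\downarrow0$. Dominated convergence, first in $s$ and then in $t$, proves \eqref{two point}.

\medskip\noindent\emph{Step 3: Arcs which touch coincide.}
By \eqref{two point} and Fatou's lemma, almost every $t$ is admissible and satisfies
\begin{equation}\label{regular}
\liminf_{r\downarrow0}r^{-1}J_{r^2}(t)<\infty.
\end{equation}
Call such times \emph{regular}. At a regular time consider two arcs through a common point. They are graphs of $f,g\in W^{2,2}(-2\ell,2\ell)$, for some $\ell>0$, with $|f'|,|g'|\le1$ and $f(0)=g(0)$. Suppose that $w=f-g$ does not vanish identically on $(-\ell,\ell)$, and let
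\[
S_r=\{\xi\in(-\ell,\ell):0<|w(\xi)|<r\}.
\]
Then $|S_r|\to0$ as $r\downarrow0$, while $\int_{S_r}|w'|\ge r$ for small $r$.

If $\xi\in S_r$ and $|\xi'-\xi|<r$, the points $x=(\xi,f(\xi))$ and $y=(\xi',g(\xi'))$ are at distance at most $3r$, so $G_{r^2}(x-y)\ge cr^{-2}$. Also $|f'(\xi)-g'(\xi')|\le2|\tau\wedge\tilde\tau|$, and thus
\[
|w'(\xi)|^2\le8|\tau\wedge\tilde\tau|^2+2|g'(\xi')-g'(\xi)|^2.
\]
Integrating over these pairs $(\xi,\xi')$ and using the Cauchy-Schwarz inequality, we find
\[
\frac{2r^3}{|S_r|}\le2r\int_{S_r}|w'|^2\le Cr^2J_{r^2}(t)+Cr^3\int|g''|^2.
\]
This contradicts \eqref{regular}. Hence any two arcs through a point coincide near that point. So at a regular time $\mu_t$ is a finite sum of pairwise disjoint $C^{1,1/2}$ Jordan curves, each with a constant integer multiplicity.

\medskip\noindent\emph{Step 4: Conclusion.}
Let $t_1$ be regular and write $\mu_{t_1}=\sum_im_i\HH^1\llcorner\Gamma_i$. The level set flow of $\bigcup_i\Gamma_i$ consists of the classical evolutions $\Gamma_i(t)$, which stay disjoint and are smooth for $t>t_1$ until they shrink to points \cite{GH,Gr,La}. It contains the support of $\mu_t$ for $t\geq t_1$, see \cite[Section 10]{Il}. Thus at regular times $t\ge t_1$ we have $\mu_t=\sum_im_i(t)\HH^1\llcorner\Gamma_i(t)$, where the sum runs over the surviving curves and $m_i(t)\ge0$ are integers.

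Apply \eqref{Brakke} with $\phi=1$ near the space-time track of $\Gamma_i$ and $\phi=0$ near the other tracks. This shows that $m_i(t)\HH^1(\Gamma_i(t))$ is non-increasing along regular times. The length is continuous and positive before extinction, $m_i(t)$ is an integer, and regular times are dense. Therefore $m_i(t)$ is itself non-increasing.

Let $\theta_t$ denote the multiplicity of $\mu_t$. We have $\theta_{t_1}\ge1$ a.e.\ on $\partial^*E(t_1)$ and $\mu_{t_1}(\R^2)\le P(E_0)$. So for regular $t>t_1$,
\[
\mu_t(\{\theta_t\ge2\})\le\mu_{t_1}(\{\theta_{t_1}\ge2\})\le2\int(\theta_{t_1}-1)_+\,d\HH^1\le2\big(P(E_0)-P(E(t_1))\big).
\]
By lower semicontinuity the right-hand side tends to zero as $t_1\downarrow0$. Thus $\mu_t$ has multiplicity one. The parity statement in Theorem \ref{thm DS} now gives $\mu_t=|D\chi_{E(t)}|$, which proves \eqref{goal}.
\end{proof}

In three dimensions we use the following result.

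\begin{thm}[{Bamler-Kleiner \cite[Theorems 1.1, 1.8 and 1.9]{BK}}]\label{thm BK}
Let $E_0\subset\R^3$ be smooth, bounded and non-fattening. Let $u=u^{E_0}$ and $M_t=\{u(t)=0\}$. Then $\{u=0\}$ coincides with the outermost and the innermost flow, that is, with the space-time boundaries of $\{u\ge0\}$ and of $\{u\le0\}$. It is the support of a Brakke flow of multiplicity one. It is a smooth mean curvature flow outside a closed set $\Sigma$ of parabolic Minkowski dimension at most one, and almost every time slice of $\Sigma$ is empty.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm all}(iii)]
By Corollary \ref{cor trap}(ii), $\mu_t$ is supported in $M_t$, and $E(t)=\{u(t)>0\}$ for a.e.\ $t$. By Theorem \ref{thm BK}, $u$ changes sign across $\{u=0\}\setminus\Sigma$. Hence, for a.e.\ $t$, the surface $M_t$ is smooth, $P(E(t))=\HH^2(M_t)$, and $\mu_t\ge\HH^2\llcorner M_t$. Testing the first variation of $\mu_t$ with vector fields normal to $M_t$ shows that the normal part of $\bH$ is the mean curvature vector $\bH_M$ of $M_t$. So \eqref{Brakke} with $\phi=1$ yields
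\begin{equation}\label{upper}
\mu_t(\R^3)\le P(E_0)-\int_0^t\!\!\int_{M_{t'}}|\bH_M|^2\,d\HH^2\,dt'.
\end{equation}

It remains to check that no area is lost on $\Sigma$; see \cite{Pa} for results of this type. Huisken's monotonicity formula \cite{Hu} gives $\HH^2(M_t\cap B_r(x))\le Cr^2$ for a.e.\ $t$ and all $x,r$. For small $r$, the set $\Sigma$ is covered by $r^{-3/2}$ parabolic balls of radius $r$. Choose a smooth $\phi_r$ with values in $[0,1]$ which vanishes near $\Sigma$, equals $1$ outside the parabolic $r$-neighborhood of $\Sigma$, and satisfies $|\partial_t\phi_r|+|D\phi_r|^2\le Cr^{-2}$. Then
\[
\int_0^\infty\!\!\int_{M_t}\big(|\partial_t\phi_r|+|D\phi_r|^2\big)\,d\HH^2\,dt\le Cr^{-2}\,r^{-3/2}\,r^4\to0.
\]
The flow is smooth on the support of $\phi_r$, so
\[
\int_{M_t}\phi_r\,d\HH^2-\int_{M_0}\phi_r\,d\HH^2=\int_0^t\!\!\int_{M_{t'}}\big(\partial_t\phi_r+D\phi_r\cdot\bH_M-\phi_r|\bH_M|^2\big)\,d\HH^2\,dt'.
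\]
Since $\bH_M$ is square integrable by \eqref{upper}, we may let $r\downarrow0$. We find that the right-hand side of \eqref{upper} equals $\HH^2(M_t)=P(E(t))$ for a.e.\ $t$. This proves \eqref{goal}.
\end{proof}

\end{document}
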